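\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\l}{\lambda}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\epsilon}

\title[The optimal Strichartz loss for Lipschitz metrics]
{The optimal loss in Strichartz estimates for Schr\"odinger operators
with Lipschitz metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $M$ be a smooth compact manifold of dimension $n\ge2$, possibly with
boundary, and let $g$ be a Riemannian metric on $M$. We write $\Delta_g$ for the
Laplace--Beltrami operator, with Dirichlet or Neumann conditions if
$\partial M\ne\varnothing$, and give $H^s(M)$ the norm
$\|(1-\Delta_g)^{s/2}f\|_{L^2}$. This paper determines, for Lipschitz metrics, the
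least $s$ in the Strichartz estimate
\begin{equation}\label{str}
\|e^{it\Delta_g}f\|_{L^p([0,1];L^q(M))}\lesssim\|f\|_{H^s(M)},
\end{equation}
where
\begin{equation}\label{adm}
\frac2p+\frac nq=\frac n2,\qquad 2\le p\le\infty,\qquad 2\le q<\infty .
\end{equation}

On $\RR^n$ one can take $s=0$; see Keel and Tao \cite{KT}. For smooth metrics on
closed manifolds, Burq, G\'erard and Tzvetkov \cite{BGT} proved \eqref{str} with
$s=\frac1p$. For Lipschitz metrics, and hence by reflection for smooth manifolds
with boundary, Anton \cite{An} obtained $s>\frac3{2p}$. Blair, Smith and Sogge
\cite{BSS} lowered this to $s=\frac4{3p}$. They showed that nothing is lost at
frequency $\l$ on time intervals of length $\l^{-4/3}$, and then summed over
these intervals.

To our knowledge, $\frac4{3p}$ has remained the best published exponent on the
line \eqref{adm} in either of these two settings. More is known for exponents
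off that line \cite{BSS2}, for a model convex domain \cite{Iv}, and for
coefficients with special structure \cite{FS}. For the related problem of spectral
clusters, Koch, Smith and Tataru \cite{KST} followed the energy flow of a Lipschitz
metric beyond the lossless scale, and Gao, Zhang and Zhang \cite{GZZ} recently
obtained the sharp bounds for smooth boundaries in dimensions $n\ge3$.

We show that the correct loss for Lipschitz metrics is $\kappa/p$, where
\[
\kappa=\frac43-\frac2{15n}.
\]

\begin{theorem}\label{T:main}
Let $g$ be a Lipschitz metric on $M$. Then \eqref{str} holds with $s=\kappa/p$ for
every pair \eqref{adm}. Moreover, in every dimension $n\ge2$, if $\Lambda\ge1$ and
$f$ is spectrally localized to $\sqrt{-\Delta_g}\le\Lambda$, then
\begin{equation}\label{endpt}
\|e^{it\Delta_g}f\|_{L^2([0,1];L^{2n/(n-2)}(M))}\lesssim\Lambda^{\kappa/2}\|f\|_{L^2(M)} .
\end{equation}
\end{theorem}

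\begin{theorem}\label{T:sharp}
Every $M$ carries a $C^1$ metric for which \eqref{str} fails whenever $(p,q)$
satisfies \eqref{adm}, $p<\infty$, and $s<\kappa/p$.
\end{theorem}

Thus the critical exponent is attained in all dimensions and for all pairs,
including $p=2$. For $n=3$ the $L^2_tL^6_x$ estimate loses $\frac{29}{45}$
derivatives. For $n=2$, \eqref{endpt} is an $L^2_tL^\infty_x$ estimate with the power
$\frac{19}{30}$ and no logarithm. Theorem \ref{T:main} also improves on \cite{BSS}
for smooth metrics on manifolds with boundary, but we do not claim that it is sharp
in that smaller class.

The value of $\kappa$ can be predicted as follows. Rescale time so that waves of
frequency $\l$ move at about unit speed. A Lipschitz metric can guide such a wave in a
channel of width $\l^{-2/3}$, as in the examples of \cite{SS,ST}, so transverse
dispersion may be lost entirely. Along the channel, however, different energies
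travel at different speeds, and in time $\sigma$ this spreads a packet to length at
least $(\sigma/\l)^{1/2}$. The metric can counter the spreading only by delaying part
of the wave. In time $\sigma$ a ray turns through an angle $O(\sigma)$, so the delay
is $O(\sigma^3)$. The two lengths agree when $\sigma=\l^{-1/5}$. The smallest box on which a
solution can stay concentrated should therefore have dimensions
$\l^{-3/5}\times(\l^{-2/3})^{n-1}$. Its volume is $\l^{-n\kappa/2}$, and H\"older's inequality
gives the loss $\kappa/p$.

The difficulty in proving \eqref{endpt} is that a solution spread over many directions and
energies may refocus repeatedly, which matters most when $n$ is small.
In section 2 we expand $u^2$ by a Whitney decomposition, in the manner of \cite{TVV},
but in direction and energy together. Section 3 treats each piece using transverse
dispersion only. In section 4 we show that two separated pieces rarely overlap, by
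a version of the interaction identities of \cite{CGT,PV}. This suffices when the
separation is small. Section 5 handles large separations, by a pointwise kernel
bound and a stopping time argument; the use of a crude long-time bound to
limit refocusing is related to the bush counting of \cite{KST}. Section 6 proves
Theorem \ref{T:sharp} with a pair of waveguides in which the longitudinal dispersion is
cancelled. The design is that of the lattice filters used for this purpose in optics
\cite{MZ}.

\subsection*{Notation}
We write $D=-i\partial_x$, $x=(x_1,x')$, and $\|\cdot\|$ for the $L^2$ norm in all
the variables present. The time frequency $E$ corresponds to $i\partial_t$. A function is
\emph{negligible} if it is $O(\l^{-m})$ in $H^m$ for every $m$. We fix
$\chi_0\in\mathcal S(\RR)$ with $\widehat{\chi_0}$ compactly supported and $|\chi_0|\ge1$ on $[0,1]$.
The \emph{time cutoff} of an interval $[t_0,t_0+\sigma]$ is $\chi_0((t-t_0)/\sigma)$.

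\section{Reductions}

It suffices to prove \eqref{endpt}. Indeed, interpolation with conservation of mass
then gives \eqref{str} for dyadically localized data. Since $p,q\ge2$, the dyadic pieces
are summed by the Littlewood--Paley inequality for $\Delta_g$, which holds for
$1<q<\infty$ by the Gaussian heat kernel bounds and \cite{DOS}. In sections 2--5 we set
\[
q=\frac{2n}{n-2},\quad p_1=\frac{2n}{n-1},\quad \alpha=\frac{p_1}2,\quad
\sigma_0=\l^{-1/3},\quad\theta_0=\l^{-1/5}.
\]

Let $u=e^{it\Delta_g}f$ with $\|f\|=1$, so that $\|u(t)\|_{H^1}\lesssim\Lambda$. In a chart,
\begin{equation}\label{chart}
i\partial_t(\rho u)+\partial_i(\rho g^{ij}\partial_ju)=0,\qquad\rho=(\det g_{ij})^{1/2}.
\end{equation}
In a boundary chart $\{(y,x_n):x_n\ge0\}$, let $b_\eps$ be the mollification at scale $\eps$ of
$(g^{in}/g^{nn})_{i<n}(y,0)$. The map $(y,x_n)\mapsto(y+x_nb_{x_n}(y),x_n)$ is a $C^{1,1}$ change of
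coordinates near the boundary, after which $g^{in}=0$ on $x_n=0$ for $i<n$. Reflect these
coefficients oddly, the others evenly, and $u$ oddly or evenly according to the boundary
condition. Then \eqref{chart} holds across the boundary, with Lipschitz coefficients.
After a linear change of variables in a small chart, we may assume that $g^{ij}$ is defined
on $\RR^n$ and close to $\delta^{ij}$ in Lipschitz norm.

For $\l\ge1$ and $0<\sigma\le1$ put
\[
H=\frac1{2\l}D_ig^{ij}D_j,\qquad L=i\partial_t-H,\qquad
\|u\|_{X_\sigma}^2=\sigma^{-1}\|u\|^2+\sigma\|Lu\|^2 .
\]
Then $\|u\|_{L^\infty L^2}\lesssim\|u\|_{X_\sigma}$ and
$\|u\|^2_{X_\sigma}\le\sigma^{-1}\|u\|^2_{X_1}$.

\begin{proposition}\label{P:local}
If $u$ has spatial frequencies $|\xi|\approx\l$, then
$\|u\|^2_{L^2L^q}\lesssim\l^\kappa\|u\|^2_{X_1}$ on each unit cube of $\RR^{1+n}$.
\end{proposition}

We first check that this implies \eqref{endpt}. Let $\mathcal P=i\partial_t+\partial_ig^{ij}\partial_j$.
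Rescaling time by $2\l$ and summing over unit intervals, we find for $v$ of frequency $\l$ that
\begin{equation}\label{unit}
\|v\|_{L^2([0,1];L^q_{\rm loc})}\lesssim\l^{\kappa/2}
\bigl(\|v\|_{L^\infty L^2}+\l^{-1}\|\mathcal Pv\|_{L^\infty L^2}\bigr).
\end{equation}
Let $\psi$ be a cutoff in the chart, $\beta_\l$ the Littlewood--Paley multipliers, and
$S=\sum_{\l\le\Lambda}\beta_\l$. Write
\[
\psi u=(1-S)\psi u+\rho^{-1}S(\rho\psi u)+\rho^{-1}[\rho,S]\psi u .
\]
The last term is $O(1)$ in $L^q$ by Young's inequality. By \eqref{chart},
$\mathcal P(\psi u)$ is $O(\Lambda)$ in $L^2$, and $\mathcal P(\rho\psi u)$ is $O(1)$ in $H^{-1}$.
Since $g$ is Lipschitz, $[\mathcal P,\beta_\l]$ has norm $O(1)$ from $H^1$ to $L^2$, and
norm $O(\l)$ on $L^2$. The bracket in \eqref{unit} is therefore $O(\Lambda/\l)$ for
$v=\beta_\l\psi u$ with $\l>\Lambda$, and $O(1)$ for $v=\beta_\l(\rho\psi u)$. Bounded frequencies
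are covered by Bernstein's inequality. As $0<\kappa/2<1$, summation gives \eqref{endpt}.

We now decompose the function $u$ of Proposition \ref{P:local}, with $\|u\|_{X_1}=1$ and $\l$ large.
The part with $|E|\gg\l$ is $O(\l^{-1})$ in $L^2$, hence $O(1)$ in $L^2L^q$, so we assume
$|E|\lesssim\l$. A \emph{$\theta$-cell} with center $(E_0,\xi_0)$ is a set
\[
|E-E_0|\lesssim\l\theta^2,\qquad|\xi-\xi_0|\lesssim\l\theta .
\]
A function is \emph{localized} to the cell if its time frequencies obey the first condition, and
it differs negligibly from a function with Fourier support in the cell. Up to enlarging
the constants, this is preserved by factors with time frequencies $O(\l\theta^2)$ that are
smooth in $x$ at a scale $\l^c(\l\theta)^{-1}$, $c>0$. All our cutoffs are of this kind.
There will be only polynomially many pieces. We therefore discard negligible errors, and pieces
smaller than a large negative power of $\l$, without further comment.

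Let $\psi^\theta_a(E,\xi)=\psi(E/\l\theta^2-a_0,\xi/\l\theta-a')$, with $a=(a_0,a')\in\ZZ^{1+n}$, be a
smooth partition of unity subordinate to $\theta$-cells. Then
\begin{equation}\label{sq}
\sum_a\|\psi_a^\theta u\|^2_{X_\theta}\lesssim\|u\|^2_{X_\theta}.
\end{equation}
To see this, note that on frequencies of size $\l$ we may replace $H$ by $(2\l)^{-1}g^{ij}D_iD_j$ with a
bounded error. The kernels of the commutators $[g,\psi^\theta_a]$ are modulations of a single
kernel containing the factor $g(x)-g(y)$. Parseval's identity in $a$ then gives
$\sum_a\|[g,\psi_a^\theta]h\|^2\lesssim(\l\theta)^{-2}\|h\|^2$, and \eqref{sq} follows.

Fix a large constant $A$. Write $a\sim b$ if $|a'-b'|\le A$ and $|a_0-b_0|\le A^3$, and set
$m_\theta=\sum_{a\sim b}\psi^\theta_a\otimes\psi^\theta_b$. Then $m_{2\theta}=1$ on the support of
$m_\theta$, and $m_\theta=1$ on the frequencies of $u\otimes u$ once $\theta\ge C/A$. On those frequencies,
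\[
1=m_{\theta_0}+\sum_{\theta=2^k\theta_0\lesssim1/A}m_{2\theta}(1-m_\theta),\qquad
1-m_\theta=\sum_{a\not\sim b}\psi^\theta_a\otimes\psi^\theta_b .
\]
This writes $u^2$ as a sum of products $u_1u_2$, where $u_j$ is localized to a $\theta$-cell with center
$(E_j,\xi_j)$, $|\xi_j|\approx\l$. Each factor occurs in boundedly many products. Either $\theta=\theta_0$,
or the pair is \emph{separated}, meaning that one of the following holds:
\begin{itemize}
\item[(I)] $|\xi_1-\xi_2|\approx A\l\theta$;
\item[(II)] $|\xi_1-\xi_2|\lesssim A\l\theta$ and $|E_1-E_2|\approx A^3\l\theta^2$.
\end{itemize}

Next we localize each product to a space-time cube of side $\theta$, using a time cutoff and a compactly
supported cutoff in $x$. The commutators with $L$ are $O(\theta^{-1})$, so the
pieces are again square summable in $X_\theta$. By the triangle and Cauchy--Schwarz
inequalities, and $\|u\|_{X_\theta}^2\le\theta^{-1}$, it is enough to show that
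\begin{equation}\label{goal}
\|u_1u_2\|_{L^1(I;L^{q/2})}\lesssim\theta\l^\kappa\bigl((\theta_0/\theta)^{1/n}+\l^{-c}\bigr)
\end{equation}
for some $c>0$, whenever $|I|=\theta$ and $\|u_j\|_{X_\theta}\le1$.

Bernstein's inequality gives $\|u_j\|_{L^2L^q}\lesssim\l\theta\|u_j\|\le\l\theta^{3/2}$.
If $\bigl|E_j-|\xi_j|_g^2/2\l\bigr|\gg\l\theta$ on the cube, then
$\l\theta\|u_j\|\lesssim\|Lu_j\|\le\theta^{-1/2}$. The left side of \eqref{goal} is then $O(\l\theta)$,
which is more than enough.

We call $u$ a \emph{$\theta$-wave} if it is supported in a spatial cube of side
$O(\theta)$, and localized to a $\theta$-cell with $|\xi_0|\approx\l$ and
$E_0=|\xi_0|^2_g/2\l+O(\l\theta)$ on that cube. Taking any point of the cube as origin, we can choose
linear coordinates in which
\begin{equation}\label{coord}
g(0)=\mathrm{Id},\qquad\xi_0=\l ve_1+O(\l\theta),\qquad E_0=\tfrac12\l v^2,\qquad v\approx1 .
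\end{equation}
What remains to be proved is the following.

\begin{theorem}\label{T:waves}
Let $A$ be large and $\theta_0\le\theta\lesssim1/A$. Let $u_1,u_2$ be $\theta$-waves in the same cube, with
$\|u_j\|_{X_\theta}\le1$. If $\theta=\theta_0$, or if the pair is separated, then \eqref{goal} holds.
\end{theorem}

\section{The transverse estimate}

Set $\delta=\l\theta^2$ and $d=\l^{-2/3}\delta$. In this section we show that a $\theta$-wave obeys the
Strichartz estimate of dimension $n-1$, with a gain from its narrow range of energies.

\begin{lemma}\label{L:trans}
Let $\theta_0\le\theta\le\l^{-1/7}$ and $\sigma\ge\sigma_0$. If $u$ is a $\theta$-wave and $|I|=\sigma$, then
\[
\|u\|_{L^{p_1}(I;L^q)}\lesssim(1+d)^2\,\delta^{1/n}(\l^{4/3}\sigma)^{1/p_1}\|u\|_{X_\sigma}.
\]
\end{lemma}

We use the following theorem of Fujiwara \cite{Fu}. Let $V(t,y)$ be real, continuous in $t$, and smooth in
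$y\in\RR^m$, with $|\nabla_y^kV|\le C_k$ for $k\ge2$. Then the propagator of
$i\partial_t+\frac12\Delta-V$ from time $s$ to time $t$ has $L^1\to L^\infty$ norm at most $C|t-s|^{-m/2}$ for
$|t-s|\le c$, where $c$ and $C$ depend only on $m$ and the $C_k$.

\begin{proof}
Divide $I$ into intervals of length $\sigma_0$. The product of $u$ with the time cutoff of each is a $\theta$-wave
of $X_{\sigma_0}$ norm $O(\|u\|_{X_\sigma})$. It thus suffices to take $\sigma=\sigma_0$.

Cut $u$ to spatial cubes of side $c\sigma_0$, and use the coordinates \eqref{coord} in each. Then cut in $x'$
at scale $\sigma_0\theta$. Since $\|D'u\|\lesssim\l\theta\|u\|$ and $g-\mathrm{Id}=O(\sigma_0)$, the commutators
with $L$ are $O(\sigma_0^{-1})$, and the pieces are square summable in $X_{\sigma_0}$. We may therefore assume
that $u$ is supported in $|x_1|\lesssim c\sigma_0$, $|x'|\lesssim\sigma_0\theta$, that
$g-\mathrm{Id}=O(\sigma_0)$ there, and that $\|u\|\le\l^{-1/6}$ and $\|Lu\|\le\l^{1/6}$.

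Write $u=e^{i(\l vx_1-E_0t)}w$, and let $\mathcal O$ stand for any term of $L^2$ norm $O((1+d)^2\l^{1/6})$.
Put $b(x_1)=(g^{1j}(x_1,0))_{j\ge2}$ and $V=\frac12v^2(g^{11}-1)$. The terms
$(g^{1j}-b^j)D_jw$, $j\ge2$, and $\l^{-1}(g^{ij}-\delta^{ij})D_iD_jw$ have norm
$O(\sigma_0\l\theta^2\|w\|)$, so they are $\mathcal O$. Hence
\[
vg^{11}D_1w+\tfrac1{2\l}D_1^2w=Rw+\mathcal O,\qquad
R=i\partial_t-\tfrac1{2\l}|D'|^2-vb\cdot D'-\l V .
\]
On $w$ and on $D_1w$, the operator $R$ has size $O((1+d)\l^{2/3})$. Since
$\|D_1^2w\|\lesssim\l\theta\|D_1w\|$, we get $\|D_1w\|\lesssim(1+d)\l^{1/2}$. It follows that
$(g^{11}-1)D_1w=\mathcal O$. Since $[D_1,R]$ has size $O(\l)$, also $\l^{-1}D_1Rw=\mathcal O$.
Now apply to the equation the multiplier $\l^{-1}D_1(v+D_1/2\l)^{-1}$, cut off to $|\xi_1|\lesssim\l\theta$.
This shows that $\l^{-1}D_1^2w=\mathcal O$, and so
\[
vD_1w=Rw+\mathcal O .
\]
With another error $\mathcal O$, we replace $V$ by its mollification in $x'$ at scale $\l^{-2/3}$.

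For $z\in\RR$ let $w_z(x)=w((x_1-z)/v,x)$. Then
\[
iv\partial_1w_z=\bigl(\tfrac1{2\l}|D'|^2+vb\cdot D'+\l V\bigr)w_z+F_z,\qquad
\int\|F_z\|_{L^1_{x_1}L^2_{x'}}^2dz\lesssim(1+d)^4 .
\]
Let $S(x_1,y_1)$ be the unitary propagator of this equation. Remove the drift by an $x_1$-dependent
translation, and rescale $x_1$ by $v\sigma_0$ and $x'$ by $\l^{-2/3}$. Fujiwara's theorem then applies and gives
$\|S(x_1,y_1)\|_{L^1\to L^\infty}\lesssim(\l/|x_1-y_1|)^{(n-1)/2}$ on our interval, if $c$ is small.

Let $\Psi$ be a cutoff to $|\xi'|\lesssim\l\theta$ that fixes $w$ up to a negligible error, and let $J_j=[j/\delta,(j+1)/\delta]$.
By interpolation, and by Bernstein's inequality when $|j-k|\le1$,
\[
\|\Psi S(x_1,y_1)\Psi^*\|_{L^{q'}\to L^q}\lesssim\bigl(\l\delta/\langle j-k\rangle\bigr)^{2/p_1},
\qquad x_1\in J_j,\ y_1\in J_k .
\]
Choose one point in each $J_j$, and apply the $TT^*$ argument with the discrete Hardy--Littlewood--Sobolev
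inequality. With Duhamel's formula, this shows that
$c_j(z)=\sup_{x_1\in J_j}\|\Psi w_z(x_1,\cdot)\|_{L^q}$ satisfies
\[
\int\|c_j(z)\|^2_{\ell^{p_1}_j}\,dz\lesssim(1+d)^4(\l\delta)^{2/p_1}.
\]
The function $w_z$ has frequencies $O(\delta)$ in $z$. Hence
\[
c_{jk}:=\sup_{z\in J_k}c_j(z)\lesssim\delta\int\langle\delta z-k\rangle^{-2}c_j(z)\,dz,
\]
and so $\|c_{jk}\|_{\ell^2_k\ell^{p_1}_j}\lesssim(1+d)^2\delta^{1/2}(\l\delta)^{1/p_1}$. Finally, as $p_1\le q$,
\[
\|\Psi w(t)\|_{L^q}^{p_1}\lesssim\delta^{-p_1/q}\sum_{|j-k-\delta vt|\le2}c_{jk}^{p_1}.
\]
Integrating in $t$ bounds $\|\Psi w\|_{L^{p_1}L^q}$ by $(1+d)^2\delta^{1/2-1/q}\l^{1/p_1}$, as required.
\end{proof}

Take $\sigma=\theta=\theta_0$, so that $d=\l^{-1/15}$. Lemma \ref{L:trans} and H\"older's inequality in time give
\[
\|u_j\|^2_{L^2(I;L^q)}\lesssim\theta\l^{4/3}d^{2/n}=\theta\l^\kappa .
\]
This proves Theorem \ref{T:waves} for $\theta=\theta_0$.

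\section{The interaction estimate}

Let $u_1,u_2$ be a separated pair. We first find a coordinate $r(x)$ along which the two waves move with different
velocities. For real $r$ set
\[
Z_0=\l^{-1}\nabla r\cdot gD,\qquad Z=i[H,r].
\]
Then $Z-Z_0=O(\l^{-1})$ if $\nabla r$ is bounded and Lipschitz. For $v>0$ and $E_0=\l v^2/2$, expanding the last term gives the identity
\begin{equation}\label{eik}
\l v(Z-v)=(H-E_0)+\tfrac12\l v^2\bigl(|\nabla r|_g^2-1\bigr)
-\tfrac1{2\l}(D-\l v\nabla r)\cdot g(D-\l v\nabla r).
\end{equation}

In case (I), take coordinates with $g=\mathrm{Id}$ at the center of the cube. Let $e$ be the unit vector along $\xi_2-\xi_1$, and put
\[
r(x)=e\cdot x,\qquad v_j=e\cdot\xi_j/\l,\qquad\nu=\theta .
\]
Then $|v_1-v_2|\approx A\nu$.

In case (II), take the coordinates \eqref{coord} for $u_1$, and put
\[
v_j=(2E_j/\l)^{1/2},\qquad\nu=\theta^2 .
\]
Then $|v_1-v_2|\approx A^3\nu$ and $\xi_j=\l v_je_1+O(A\l\theta)$. Cut both waves in $x'$ at scale $\theta^2$.
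As in Lemma \ref{L:trans}, the pieces are square summable in $X_\theta$, with a constant depending on $A$. So we may assume that
both waves are supported in a tube $|x_1|\lesssim\theta$, $|x'-x_c'|\lesssim\theta^2$. Let $r=r(x_1)$, where $r'$
is the mollification at scale $\theta^2$ of $g^{11}(x_1,x_c')^{-1/2}$. Then $r''=O(1)$, and on the tube
\[
|\nabla r|^2_g=1+O(\theta^2),\qquad\l v_j\nabla r=\xi_j+O(A\l\theta).
\]

Let $\Gamma(t,x)=\l\theta^2(\l\theta)^n\langle(\l\theta^2t,\l\theta x)\rangle^{-n-10}$. Localization to the cell
implies that, for $k\le2$ and up to negligible errors,
\[
|(i\partial_t-E_j)u_j|\lesssim\l\theta^2\,\Gamma*|u_j|,\qquad
|(D-\xi_j)^ku_j|\lesssim(\l\theta)^k\,\Gamma*|u_j| .
\]
Thus $|(Z_0-v_j)u_j|\lesssim\nu\,\Gamma*|u_j|$ in case (I). In case (II) we use \eqref{eik} with $H=i\partial_t-L$,
and get the bound $A^2\nu\,\Gamma*|u_j|+\l^{-1}|Lu_j|$. In both cases, therefore,
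\begin{equation}\label{vel}
|(Z_0-v_j)u_j|\le CA^{-1}|v_1-v_2|\,\Gamma*|u_j|+\l^{-1}G_j,
\end{equation}
where $C$ is independent of $A$, $G_j\ge|Lu_j|$, and $\|G_j\|^2\lesssim\theta^{-1}$. The negligible errors are included in $G_j$.

Put $z=r(x)-v_1t$. A \emph{$\sigma$-box} is a set
\[
Q=\{(t,x):\ k\le t/\sigma<k+1,\ \ l\le z/\nu\sigma<l+1\},\qquad k,l\in\ZZ .
\]
We consider only
\begin{equation}\label{range}
\max\bigl(\sigma_0,(\l\theta^4)^{-1}\bigr)\le\sigma\le\theta .
\end{equation}
Let $u_{j,Q}=\chi_0(t/\sigma-k)\chi_0(z/\nu\sigma-l)u_j$. By \eqref{range}, $\nu\sigma\ge(\l\theta^2)^{-1}$ and
$\nu\sigma\ge\l^{1/15}(\l\theta)^{-1}$. So $u_{j,Q}$ is a $\theta$-wave, and $|u_{j,Q}|\ge|u_j|$ on $Q$.

\begin{lemma}\label{L:int}
If $A$ is large enough, the numbers $a_Q=\|u_{1,Q}\|_{X_\sigma}\|u_{2,Q}\|_{X_\sigma}$ satisfy
\[
\sum_Qa_Q\lesssim\theta/\sigma,\qquad\sum_Qa_Q^2\lesssim1,\qquad\sum_Qa_Q^\alpha\lesssim(\theta/\sigma)^{2-\alpha}.
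\]
\end{lemma}

\begin{proof}
The third bound follows from the first two, since $1<\alpha\le2$. For a function $h(t,x)$, define
\[
[h](t_0,z_0)=\frac1{\nu\sigma^2}\iint\Bigl\langle\frac{t-t_0}\sigma\Bigr\rangle^{-2}
\Bigl\langle\frac{z-z_0}{\nu\sigma}\Bigr\rangle^{-2}h\,dx\,dt .
\]
Let $m_j=[|u_j|^2]$, $\ell_j=[G_j^2]$, and $J_j=[\operatorname{Re}\,\overline{u_j}(Z_0-v_1)u_j]$. From $\|u_j\|_{X_\theta}\le1$ we have
\begin{equation}\label{mass}
\sup_t\int m_j\,dz\lesssim1,\quad m_j\lesssim\frac1{\nu\sigma},\quad\iint m_j\lesssim\theta,\quad\iint\ell_j\lesssim\frac1\theta .
\end{equation}
The local conservation law
$\partial_t|u|^2+\l^{-1}\operatorname{div}\operatorname{Re}(\bar u\,gDu)=2\operatorname{Im}(\bar uLu)$ gives
\[
\partial_tm_j+\partial_zJ_j=f_j,\qquad\|f_j\|_{L^1}\lesssim1 .
\]
Differentiating $\iint_{z_1<z_2}m_1(t,z_1)m_2(t,z_2)\,dz_1dz_2$ in $t$ and integrating, we obtain
\begin{equation}\label{divcurl}
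\Bigl|\iint(m_1J_2-m_2J_1)\,dz\,dt\Bigr|\lesssim1 .
\end{equation}

Since $\nu\sigma\ge(\l\theta^2)^{-1}$, the weight in $[\,\cdot\,]$ varies slowly at the scales of $\Gamma$. Hence
$[(\Gamma*|u_j|)^2]\le Cm_j$, with $C$ independent of $A$. Fixing $A$ large, we deduce from \eqref{vel} and Cauchy--Schwarz that
\[
|J_j-(v_j-v_1)m_j|\le\tfrac14|v_1-v_2|\,m_j+C\l^{-2}\nu^{-1}\ell_j .
\]
Insert this in \eqref{divcurl}, and use \eqref{mass} and $\l\nu^2\sigma\ge1$. The result is
\begin{equation}\label{overlap}
\nu\iint m_1m_2\lesssim1+(\l^2\nu^2\sigma\theta)^{-1}\lesssim1 .
\end{equation}

When $L$ is applied to $u_{j,Q}$, the derivatives of the cutoff produce Schwartz multiples of
\[
\sigma^{-1}u_j,\qquad(\nu\sigma)^{-1}(Z_0-v_1)u_j,\qquad\l^{-1}(\nu\sigma)^{-2}u_j .
\]
By \eqref{vel}, $|v_1-v_2|\lesssim\nu$, and $\l\nu^2\sigma\ge1$, it follows that
\[
\|u_{j,Q}\|^2_{X_\sigma}\lesssim\nu\sigma\,m_j(Q)+\nu\sigma^3\ell_j(Q).
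\]
Here $m_j$ and $\ell_j$ are evaluated anywhere in the rectangle corresponding to $Q$. That rectangle has area $\nu\sigma^2$, and both functions vary on it
by bounded factors. By \eqref{mass}, the first term is $O(1)$ and has sum $O(\theta/\sigma)$, while the second has sum
$O(\sigma/\theta)=O(1)$. By \eqref{overlap}, $\sum_Q\nu^2\sigma^2m_1(Q)m_2(Q)\lesssim1$. These facts give the lemma.
\end{proof}

We can now treat small separations. Let $\eps_0=1/(400n)$, and suppose that $\theta\le\l^{-1/6+\eps_0}$.
Take $\sigma=\sigma_0\max(1,d^{-2})$, which is the least value allowed by \eqref{range}. It is at most $\theta$ because
$\theta\ge\theta_0$. Since $\alpha\le q/2$, Lemmas \ref{L:trans} and \ref{L:int} give
\[
\|u_1u_2\|^\alpha_{L^\alpha L^{q/2}}\le\sum_Q\|u_1u_2\|^\alpha_{L^\alpha L^{q/2}(Q)}
\lesssim\bigl((1+d)^4\delta^{2/n}\bigr)^\alpha\l^{4/3}\sigma\,(\theta/\sigma)^{2-\alpha}.
\]
As $1/\alpha=1-1/n$, H\"older's inequality on $I$ yields
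\[
\|u_1u_2\|_{L^1(I;L^{q/2})}\lesssim\theta\l^{4/3}(1+d)^4(d^2\sigma/\theta)^{1/n}
\lesssim\theta\l^\kappa(1+d)^5(\theta_0/\theta)^{1/n}.
\]
If $d\le1$, this is \eqref{goal}. If $d\ge1$, then $(\theta_0/\theta)^{1/n}\le\l^{-1/(30n)}$ and
$d^5\le\l^{10\eps_0}=\l^{1/(40n)}$, so \eqref{goal} again follows.

\section{The dispersive estimate}

It remains to treat $\theta\ge\l^{-1/6+\eps_0}$. For this we need a pointwise bound beyond the time
$\sigma_0$. Fix a small $\eps>0$, let $K=\l^\eps$, and write $X\lessapprox Y$ if $X\le C_\eps K^CY$ with $C=C(n)$.

For $\sigma_0\le\sigma\le\l^{-1/4}$, let $\mu=\l\sigma$. Let $H_\mu$ be obtained from $H$ by smoothly truncating
$g$ to frequencies at most $\mu$, and put $U(t)=e^{-itH_\mu}$. Let $B=\beta(D/\l)$, with
$\beta\in C_c^\infty(\RR^n\setminus0)$ real.

\begin{lemma}\label{L:kernel}
If $\sigma/K\le|s|\le\sigma$, then $\|BU(s)B\|_{L^1\to L^\infty}\lessapprox\mu^{n-1}(\l/\sigma)^{1/2}$.
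\end{lemma}

\begin{proof}
We may take $s>0$. In this proof $g$ denotes the truncated metric. Decompose
$B\delta_y=\sum_a\phi_{y,a}$ smoothly into frequency cubes of side $R=K\mu$, with centers $\xi_a$. Each $\phi_{y,a}$ is a bump at
scale $R^{-1}$, with $\|\phi_{y,a}\|^2\lessapprox\mu^n$. We claim that for $|t|\le2\sigma$ the function $U(t)\phi_{y,a}$ is negligible outside
each of the regions
\begin{equation}\label{coh}
|\xi-\xi_a|\le CR,\qquad|x-y-t\l^{-1}g(y)\xi_a|\le K^2\sigma^2 .
\end{equation}
For either region, take cutoffs $\chi_1,\dots,\chi_m$ that equal $1$ outside it and vanish on its concentric half, with
$\chi_{k+1}=1$ near the support of $\chi_k$. Up to negligible errors,
\[
\frac d{dt}\|\chi_kU(t)\phi_{y,a}\|\lesssim(K\sigma)^{-1}\|\chi_{k+1}U(t)\phi_{y,a}\| .
\]
For the first region, this holds because $[H_\mu,\chi_k(D)]$ has norm $O(\l/R)$ and $g$ shifts frequencies by at most $\mu\ll R$.
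For the second, it holds because the velocity $\l^{-1}g(x)\xi$ is within $O(K\sigma)$ of $\l^{-1}g(y)\xi_a$ when $x$ is in that region and $\xi$ is in the first.
Iteration gains $K^{1-m}$. Higher Sobolev norms grow at most polynomially in $\l$, so the claim follows by interpolation.

The kernel to be estimated is $\sum_{a,b}\langle U(s)\phi_{y,a},\phi_{x,b}\rangle$. By \eqref{coh}, only
$\lessapprox1$ terms are not negligible, and we fix one of them. Choose linear coordinates with $y=0$, $g(0)=\mathrm{Id}$ and $x=|x|e_1$. Put
\[
r(x_1)=\int_0^{x_1}g^{11}(\tau,0)^{-1/2}d\tau,\qquad v=r(|x|)/s\approx1,\qquad E_0=\l v^2/2 .
\]
By \eqref{coh}, both $\xi_a$ and $\xi_b$ are within $K^C\mu$ of $\l ve_1$. Let $\phi$ be either of the two bumps. For $|t|\le2\sigma$, the function
$U(t)\phi$ is concentrated where $|x_1|\lesssim\sigma$ and $|x'|\lessapprox\sigma^2$. There
$\bigl||\nabla r|_g^2-1\bigr|\lessapprox\sigma^2$ and $\nabla r=e_1+O(\sigma)$. So \eqref{eik}, with $Z=i[H_\mu,r]$, gives
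\[
\bigl\|\bigl(Z-v-(\l v)^{-1}(H_\mu-E_0)\bigr)U(t)\phi\bigr\|\lessapprox\sigma^2\|\phi\| .
\]
If $r_\phi$ is the value of $r$ at the center of $\phi$, then $\|(r-r_\phi)\phi\|\lesssim\mu^{-1}\|\phi\|$. Also
\[
rU(t)-U(t)r=\int_0^tU(t-t')ZU(t')\,dt' .
\]
For any two of our bumps $\phi,\phi'$, let $k(t)=e^{iE_0t}\langle U(t)\phi,\phi'\rangle$. Since $\sigma^3\le\mu^{-1}$, we conclude that
\begin{equation}\label{ode}
\Bigl|(r_{\phi'}-r_\phi-tv)\,k(t)-\frac{it}{\l v}\,k'(t)\Bigr|\lessapprox\mu^{n-1},\qquad|t|\le2\sigma .
\end{equation}

Let $h=c(s/\l)^{1/2}$ with $c$ small, and first take $\phi'=\phi$. We have $|k|\lessapprox\mu^n$ and $|k'|\lessapprox\mu^{n+1}$, so
\eqref{ode} gives $|k(t)|\lessapprox\mu^{n-1}|t|^{-1}+\mu^{n+1}\l^{-1}$. As $h\mu^2\le\l$, it follows that
\begin{equation}\label{bern}
\Bigl\|\int_0^he^{iE_0t}U(t)\phi\,dt\Bigr\|^2\le h\int_{-h}^h|k(t)|\,dt\lessapprox h\mu^{n-1}.
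\end{equation}

Now take $\phi=\phi_{y,a}$ and $\phi'=\phi_{x,b}$, so that $r_{\phi'}-r_\phi=sv$. For $|t-s|\le h$, \eqref{ode} gives
\[
|k'(t)|\le Cc^2h^{-1}|k(t)|+C_\eps K^Ch^{-2}\mu^{n-1}.
\]
For $c$ small, this implies $|k(t)-k(s)|\le\frac12|k(s)|+C_\eps K^Ch^{-1}\mu^{n-1}$. Hence
\[
|k(s)|\lessapprox h^{-2}\Bigl|\int_0^h\!\!\int_0^hk(s+t_1-t_2)\,dt_1dt_2\Bigr|+h^{-1}\mu^{n-1}
\lessapprox h^{-1}\mu^{n-1},
\]
by Cauchy--Schwarz and \eqref{bern} for $\phi$ and $\phi'$.
\end{proof}

The next lemma says that the large values of $\|u(t)\|_{L^q}$ obey a lossless estimate on intervals much longer than $\sigma_0$.

\begin{lemma}\label{L:large}
Let $\sigma=N\sigma_0$ with $1\le N\le\l^{1/12}$, and let $S$ be a measurable subset of an interval of length $\sigma$.
If $u$ has frequencies $|\xi|\approx\l$, then
\[
\|u\|^2_{L^2(S;L^q)}\lessapprox\bigl(\l+\l^{4/3}N^{2-3/n}|S|\bigr)\|u\|^2_{X_\sigma}.
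\]
\end{lemma}

\begin{proof}
The estimate \cite[(2.4)]{BSS} states, in our time scale, that for $|I|=\sigma_0$ and any pair $(p,\tilde q)$ satisfying \eqref{adm},
\[
\|u\|_{L^p(I;L^{\tilde q})}\lesssim\l^{1/p}\bigl(\|u\|_{L^\infty(I;L^2)}+\|Lu\|_{L^1(I;L^2)}\bigr).
\]
This gives the case $N=1$. When $n=2$ we take $p$ close to $2$ and use Bernstein's and H\"older's inequalities.

We now deduce the lemma for $\sigma$ from the lemma for $\sigma'=\max(\sigma_0,\sigma/K)$. Choose $B$ with $Bu=u$.
Since $\|(H-H_\mu)u\|\lesssim\sigma^{-1}\|u\|$, Duhamel's formula reduces matters to bounding
$\mathcal Tf=1_S(t)BU(t)f$ from $L^2$ to $L^2L^q$. Cover the interval by consecutive intervals $I_l$ of length $\sigma'$, and
separate the adjacent pairs in $\mathcal T\mathcal T^*$ from the others. This gives
\[
\|\mathcal T\|^2\le3\max_l\|1_{I_l}\mathcal T\|^2+|S|\sup_{\sigma/K\le|s|\le\sigma}\|BU(s)B\|_{L^{q'}\to L^q}.
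\]
As $[B,H_\mu]$ is bounded on $L^2$, the product of $BU(t)f$ with the time cutoff of $I_l$ has $X_{\sigma'}$ norm $O(\|f\|)$.
The lemma for $\sigma'$ therefore bounds the first term. By Lemma \ref{L:kernel} and interpolation, the supremum is
\[
\lessapprox\bigl(\mu^{n-1}(\l/\sigma)^{1/2}\bigr)^{2/n}=\l^{4/3}N^{2-3/n}.
\]
There are $O(1/\eps)$ steps. Each enlarges the frequency annulus and multiplies the previous bound by a constant, so the powers of $K$ do not accumulate.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{T:waves}]
Let $\theta\ge\l^{-1/6+\eps_0}$, and let $N_1\approx\l^{1/15+\eps_0}$ be a power of $2$. For dyadic $1\le N\le N_1$, the scale $\sigma=N\sigma_0$
satisfies \eqref{range} and the hypothesis of Lemma \ref{L:large}. Each $\sigma$-box is the union of four $\sigma/2$-boxes.

For a $\sigma$-box $Q$, let $F_Q(t)$ be the $L^{q/2}$ norm of $u_1u_2$ over the slice of $Q$ at time $t$.
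Applying Lemma \ref{L:large} to $u_{1,Q}$ and $u_{2,Q}$, we find for every set of times $S$ that
\[
\int_SF_Q\,dt\le K_1\bigl(\l+\l^{4/3}N^{2-3/n}|S|\bigr)a_Q,\qquad K_1\lessapprox1 .
\]
Let $S_Q=\{t:F_Q(t)>2K_1\l^{4/3}N^{2-3/n}a_Q\}$. For $S=S_Q$ the second term can be absorbed, and so
\begin{equation}\label{high}
\int_{S_Q}F_Q\,dt\lessapprox\l a_Q .
\end{equation}
Let $\Omega_N$ be the union, over all $\sigma$-boxes $Q$, of the sets $\{(t,x)\in Q:t\in S_Q\}$. Space-time is covered by
$\Omega_{N_1}$, the complement $\Omega_1^c$, and the sets $\Omega_{N/2}\setminus\Omega_N$ for $2\le N\le N_1$.

On the first set, \eqref{high} and Lemma \ref{L:int} give
\[
\|u_1u_2\|_{L^1L^{q/2}(\Omega_{N_1})}\lessapprox\l\sum_Qa_Q\lesssim\theta\l^{4/3}N_1^{-1}\lesssim\theta\l^{\kappa-\eps_0}.
\]

Next let $Q'$ be a $\sigma/2$-box with parent $Q$. For $t\notin S_Q$ we have
$F_{Q'}(t)\le F_Q(t)\lessapprox\l^{4/3}N^{2-3/n}a_Q$. Combine this with \eqref{high} for $Q'$. By H\"older's inequality and
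Lemma \ref{L:int} at both scales,
\begin{align*}
\|u_1u_2\|^\alpha_{L^\alpha L^{q/2}(\Omega_{N/2}\setminus\Omega_N)}
&\le\sum_{Q'}\int_{S_{Q'}\setminus S_Q}F_{Q'}^\alpha\,dt
\lessapprox\l\bigl(\l^{4/3}N^{2-3/n}\bigr)^{\alpha-1}\sum_{Q'}a_{Q'}a_Q^{\alpha-1}\\
&\lesssim\l\bigl(\l^{4/3}N^{2-3/n}\bigr)^{\alpha-1}(\theta/\sigma)^{2-\alpha}.
\end{align*}
The same bound holds on $\Omega_1^c$ with $N=1$, since there $F_Q\lessapprox\l^{4/3}a_Q$ on an interval of length $\sigma_0$.
By H\"older's inequality on $I$, each of these sets contributes to \eqref{goal} an amount
\[
\lessapprox\theta\l^\kappa(\theta_0/\theta)^{1/n}N^{-(n-1)(n-3)/n^2}.
\]
For $n\ge3$ this is at most $\theta\l^{\kappa-1/(30n)}$. For $n=2$ we have
\[
(\theta_0/\theta)^{1/2}N^{1/4}\lesssim\l^{-1/60-\eps_0/2}\,\l^{1/60+\eps_0/4}=\l^{-\eps_0/4}.
\]
There are $O(\log\l)$ values of $N$. Taking $\eps$ small gives \eqref{goal}, and completes the proof of Theorem \ref{T:main}.
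\end{proof}

\section{The counterexample}

In this section the variables are $(x,y)\in(\RR/\ZZ)\times\RR^{n-1}$, and $t$ is the original time. Implicit constants may depend on $\eps$,
and $o(1)$ refers to the limit $\l\to\infty$.

\begin{proposition}\label{P:ex}
Let $\eps>0$ be small and $\l$ large. There are a smooth metric $g$ and a function $u(t,x,y)$ with the following properties.
\begin{itemize}
\item[(a)] Both $g-\mathrm{Id}$ and $u$ are supported in $|y|\le\l^{-1/3}$, and $\|g-\mathrm{Id}\|_{C^1}=o(1)$.
\item[(b)] $\|u(0)\|\lesssim1$, $\|\Delta_gu(0)\|\lesssim\l^2$, and $\|(i\partial_t+\Delta_g)u(t)\|\le\l^{-1}$ for all $t$.
\item[(c)] For $t$ in a subset of $[0,1]$ of measure $\gtrsim1$, there is a set $S_t$ with
$|S_t|\lesssim\l^{-n\kappa/2+2n\eps}$ and $\|u(t)\|_{L^2(S_t)}\gtrsim1$.
\end{itemize}
\end{proposition}

This implies Theorem \ref{T:sharp}. Give $M$ a smooth metric in which a neighborhood of some interior circle is a flat product.
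For $\eps_k\to0$ and $\l_k\to\infty$ sufficiently fast, insert the metrics of Proposition \ref{P:ex} in disjoint tubes around parallel circles.
The resulting metric is $C^1$. By (b) and Duhamel's formula, (c) also holds for the exact solution with data $u(0)$, and
$\|u(0)\|_{H^s}\lesssim\l^s$ for $0\le s\le2$. Since $\frac12-\frac1q=\frac2{np}$, H\"older's inequality on $S_t$ bounds the $L^pL^q$ norm of
this solution below by $c(\eps_k)\l_k^{\kappa/p-2\eps_k}$. If $\l_k$ grows fast enough, this contradicts \eqref{str} for every $s<\kappa/p$.

We prove the proposition by constructing quasimodes whose eigenvalues form an arithmetic progression.
Fix an integer $J\ge7/\eps$, and set
\[
w=\l^{-2/3+\eps},\quad\eta=(\l w)^{-2},\quad B=\l^\eps,\quad T\approx\l^{-1/5+\eps},\quad P=(4+5J)T,
\]
where $T$ is chosen so that $1/P$ is an integer. The metric will have period $P$ in $x$. We consider frequencies $\tau$ with $\tau/\l=1+o(1)$.

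\subsection*{Guides}
Let $Y=y/w$. For a function $W(x,Y)\ge0$, consider
\[
g=(1+\eta W)\,dx^2+(1+\eta W)^{1/(n-1)}dy^2 .
\]
Multiplied by $1+\eta W$, the equation $(\Delta_g+\tau^2)f=0$ becomes
\begin{equation}\label{helm}
\partial_x^2f+\tau^2f-w^{-2}\mathcal Lf=0,\qquad
\mathcal L=-\partial_Y\cdot(1+\eta W)^{\frac{n-2}{n-1}}\partial_Y-(\tau/\l)^2W .
\end{equation}
Fix a radial $\varphi\ge0$, smooth and supported in the unit ball, such that $-\Delta_Y-\varphi$ has a negative eigenvalue.
For $W=\varphi$, the operator $\mathcal L$ has a positive, normalized, exponentially decaying ground state $\psi$, with eigenvalue $\mu<0$.
This gives the guided mode $e^{ik_*x}\psi(Y)$, where $k_*=(\tau^2-w^{-2}\mu)^{1/2}$.

Now take two guides, $W=\varphi(Y-be_1)+\varphi(Y+be_1)$, with $b_0\le b\le B$ and $b_0$ a large constant.
Restrict $\mathcal L$ to functions that are even or odd in $Y_1$. Localizing to the two wells shows that each restriction has a simple lowest eigenvalue
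$\mu_\pm=\mu+O(e^{-cb})$, separated from the rest of its spectrum by a uniform gap. The real normalized eigenfunctions are
\[
\psi_\pm=2^{-1/2}\bigl(\psi(Y-be_1)\pm\psi(Y+be_1)\bigr)+O(e^{-cb}).
\]
They decay exponentially away from the wells. Their derivatives in $b$ and $\tau/\l$, and those of $\mu_\pm$, are uniformly bounded.
At $b=b_0$ we have $\mu_--\mu_+\gtrsim1$, because the ground state is simple and even. At $b=B$ the errors are negligible, and the guides are
uncoupled. A wave is then described by its two amplitudes, a vector in $\mathbb C^2$.

We cut off all modes at distance $Bw/4$ from the axes of the guides, with negligible errors. Note that $\eta/w=\l^{-3\eps}$, so these metrics
are within $o(1)$ of the Euclidean metric in $C^1$. Let
\[
\mathsf X=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad\mathsf Z=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]

\subsection*{Couplers}
On $0\le x\le T$, let $b=b(x)$ decrease from $B$ to $b_0$. We take $b$ constant near both ends, with $|b^{(j)}|\lesssim BT^{-j}$.
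In each parity class we look for a solution of \eqref{helm} of the form
\[
f=e^{i\int_0^xk}(\psi_\pm+a),\qquad k=k_0+\frac{k_1}{\l w^2},\qquad k_0=(\tau^2-w^{-2}\mu_\pm)^{1/2},
\]
with $a\perp\psi_\pm$. The equation for $(a,k_1)$ is
\[
(\mathcal L-\mu_\pm)a+\frac{2k_0}\l k_1\psi_\pm
=\bigl(w^2(\partial_x^2+2ik\partial_x+ik')-\eta k_1^2\bigr)(\psi_\pm+a)-\frac{2k_0}\l k_1a .
\]
The left side is uniformly invertible. Let $\varepsilon=\l w^2B/T\approx\l^{-2/15+2\eps}$. At $(a,k_1)=0$ the right side is $O(\varepsilon)$, as are its derivatives under
$(T/B)\partial_x$ and $\l\partial_\tau$. Each step of iteration gains another factor $\varepsilon$ in all these norms.
Finitely many steps therefore solve \eqref{helm} up to an error $O(\l^{-20})$.

The iterates vanish where $b$ is locally constant. They decay exponentially away from the wells, because $\mathcal L-\mu_\pm=-\Delta_Y+|\mu_\pm|$ there.
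Since $\langle\partial_x\psi_\pm,\psi_\pm\rangle=0$, we have $k_1=O(\varepsilon^2)$, and hence $\operatorname{Im}\int_0^xk=o(1)$.

A \emph{coupler} consists of this ramp, a segment of length $h$ with $b=b_0$, the mirror image of the ramp, and a segment of length $T-h$
with $b=B$. On the second ramp we continue $f$ by a unimodular multiple of its reflected complex conjugate. Thus the coupler multiplies the even
and odd modes by $e^{i\phi_\pm}$, where
\[
\phi_\pm=2\operatorname{Re}\int_0^Tk\,dx+hk_0|_{b=b_0}+(T-h)k_* .
\]
These phases satisfy
\begin{equation}\label{phases}
\partial_\tau^j(\phi_\pm-3T\tau)=O\bigl(\l^{-j}T/(\l w^2)\bigr),\qquad j\ge0 .
\end{equation}
The action on the two amplitudes is $e^{i(\phi_++\phi_-)/2}e^{i(\phi_+-\phi_-)\mathsf X/2}$.
At $\tau=\l$, the number $(\phi_+-\phi_-)/2$ is affine in $h$, with slope $\approx(\l w^2)^{-1}\gg T^{-1}$. We can therefore make it equal
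modulo $2\pi$ to any \emph{angle} in $[-2,2]$, with $h$ depending continuously on the angle.

\subsection*{Delays}
Put $\ell=(P/\gamma\l)^{1/2}\approx\l^{-3/5+\eps/2}$, where the constant $\gamma>0$ will be chosen below. A \emph{delay} is a section of length $T$ in which
one guide is longer than the other by some $\ell'\approx\ell$.

To construct it, bend the axis of that guide away from the other, by a plane bump of height $O((\ell T)^{1/2})$ supported in the interior of the section.
The curvature $\mathsf k$ of the bent axis is $O((\ell/T^3)^{1/2})=o(1)$, and $\mathsf k'=o(1/T)$. In Fermi coordinates about this axis, the Euclidean metric is
$(1-\mathsf k(x)y_1)^2dx^2+dy^2$. Replace it by the metric of the straight guide for $|y|\le Bw/4$, interpolating with a cutoff in $|y|\le Bw/2$.
This is a change of size $o(1)$ in $C^1$, and it makes the bent guide isometric to a straight one. The delay therefore acts by
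$e^{ik_*(T+\ell'/2)}e^{\pm ik_*\ell'\mathsf Z/2}$, the sign depending on which guide is bent.

\subsection*{Cancelling the dispersion}
One period begins with a straight section of length $T$ and a coupler of angle $\pi/2$. For each $j=1,\dots,J$, there follow a delay $\ell_j$
in the first guide, a coupler of angle $\alpha_j$, and a delay $\ell_j$ in the second guide. We choose
\[
\ell_j=j\ell+O(\l^{-1}),\qquad k_*(\l)\ell_j\equiv\pi/4\pmod{2\pi}.
\]
Property (a) holds for the resulting metric.

Define $\zeta$ by $\tau^2=\l^2+2\l\zeta/\ell$, for $|\zeta|\le1$. The $\zeta$-derivatives of the functions $\phi_\pm-3T\tau$ in \eqref{phases} are
$O(\eta T/\ell)=o(1)$, and so are those of $T(k_*-\tau)$. Hence the transfer matrix of one period is the unitary matrix
\[
e^{i\tau(P+\sum\ell_j)+i\vartheta}\bigl(\mathcal M(\zeta,\alpha)+o(1)\bigr),\qquad
\mathcal M=\Bigl(\prod_{j}e^{-i\beta_j\mathsf Z/2}e^{i\alpha_j\mathsf X}e^{i\beta_j\mathsf Z/2}\Bigr)\,i\mathsf X .
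\]
Here $\beta_j=\frac\pi4+j\zeta$, the real number $\vartheta$ is independent of $\zeta$, and the error is $o(1)$ in $C^{J+2}_\zeta$, uniformly in
$\alpha=(\alpha_1,\dots,\alpha_J)$.

For small $\alpha$, the matrix $\mathcal M$ has a simple eigenvalue $e^{i\Theta}$ near $i$, with eigenvector near $(1,1)/\sqrt2$, and
\[
\Theta(\zeta,\alpha)=\frac\pi2+\sum_j\alpha_j\cos\Bigl(\frac\pi4+j\zeta\Bigr)+O(|\alpha|^2).
\]
The map $\mathcal J(\alpha)=(\partial_\zeta^m\Theta(0,\alpha))_{2\le m\le J+1}$ does not depend on $\l$ or $\gamma$, and it vanishes at $0$.
Its differential there has entries $j^m\cos(\frac\pi4+\frac{m\pi}2)$, so it is invertible by Vandermonde's formula. Fix a small open ball about $0$ on which
$\mathcal J$ is a diffeomorphism, and fix $\gamma>0$ such that $(\gamma,0,\dots,0)$ lies in the image of this ball.

Let $e^{i\Phi(\zeta)}$ be the corresponding eigenvalue of the full transfer matrix. We have $P\partial_\zeta^2\tau=-\gamma+o(1)$, and the higher derivatives of $P\tau$ are $o(1)$. Thus
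\[
\bigl(\Phi^{(m)}(0)\bigr)_{2\le m\le J+1}=\mathcal J(\alpha)-(\gamma,0,\dots,0)+o(1).
\]
The left side is continuous in $\alpha$. By Brouwer's fixed point theorem, for large $\l$ we can choose $\alpha$ so that it vanishes. Since
$\Phi^{(J+2)}=O(1)$, we then have
\begin{equation}\label{linear}
\Phi(\zeta)=\Phi(0)+\Phi'(0)\zeta+O(\l^{-7})\quad\text{for }|\zeta|\le\l^{-\eps},\qquad\Phi'(0)\approx P/\ell .
\end{equation}

\begin{proof}[Proof of Proposition \ref{P:ex}]
Define $\zeta_m$ by $\Phi(0)+\Phi'(0)\zeta_m=2\pi mP$. The condition $|\zeta_m|\le\l^{-\eps}$ holds for
\[
N\approx\l^{-\eps}/\ell\approx\l^{3/5-3\eps/2}
\]
consecutive integers $m$; let $m_0$ be one of them. The corresponding values $\tau_m^2$ form an arithmetic progression, with step $\omega\approx\l$.

Propagate the unit eigenvector at $\zeta_m$ through one period, and multiply by $e^{2\pi imlP}$ on the $l$-th period. This closes up around the circle.
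By \eqref{linear}, the mismatches at all junctions are $O(\l^{-7})$, and we remove them with cutoffs on the straight parts. We obtain functions $f_m$ with
\[
\|f_m\|\approx1,\qquad\|(\Delta_g+\tau_m^2)f_m\|\lesssim\l^{-5}.
\]
By self-adjointness, $|\langle f_m,f_{m'}\rangle|\lesssim\l^{-5}$ for $m\ne m'$. Hence
\[
u(t)=N^{-1/2}\sum_me^{-it\tau_m^2}f_m
\]
satisfies (b).

Let $x=lP+x_*$ with $T/4\le x_*\le3T/4$, and let $|y-Bwe_1|\le w$. Normalize the eigenvectors to have positive first entry. The $m$-th term of the sum then has
modulus $\approx w^{-(n-1)/2}$, and its phase is
\[
2\pi mlP+k_*(\tau_m)x_*-t\tau_m^2 .
\]
Taylor's formula gives $k_*(\tau_m)=k_*(\tau_{m_0})+c_1(m-m_0)+O(N^2/\l)$ with $c_1\approx1$, and we have $TN^2/\l\lesssim\l^{-2\eps}$.
Up to a term independent of $m$ and an error $o(1)$, the phase therefore equals
\[
(m-m_0)(2\pi lP+c_1x_*-\omega t).
\]
For $t$ in a subset of $[0,1]$ of measure $\gtrsim T/P\gtrsim1$, the second factor lies in $2\pi\ZZ$ for some $l$ and some $x_*\in[T/3,2T/3]$.
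Within distance $c/N$ of that value of $x_*$, the terms add without cancellation. Thus $|u(t)|\gtrsim(Nw^{1-n})^{1/2}$ on a set $S_t$ of measure
\[
|S_t|\approx w^{n-1}/N\lesssim\l^{-n\kappa/2+2n\eps}.
\]
This proves (c).
\end{proof}

\begin{thebibliography}{99}
\bibitem{An} R. Anton, \emph{Strichartz inequalities for Lipschitz metrics on manifolds and nonlinear Schr\"odinger equation on domains}, Bull. Soc. Math. France 136 (2008).
\bibitem{BSS} M. D. Blair, H. F. Smith and C. D. Sogge, \emph{On Strichartz estimates for Schr\"odinger operators in compact manifolds with boundary}, Proc. Amer. Math. Soc. 136 (2008); arXiv:math/0609455.
\bibitem{BSS2} M. D. Blair, H. F. Smith and C. D. Sogge, \emph{Strichartz estimates and the nonlinear Schr\"odinger equation on manifolds with boundary}, Math. Ann. 354 (2012).
\bibitem{BGT} N. Burq, P. G\'erard and N. Tzvetkov, \emph{Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds}, Amer. J. Math. 126 (2004).
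\bibitem{CGT} J. Colliander, M. Grillakis and N. Tzirakis, \emph{Tensor products and correlation estimates with applications to nonlinear Schr\"odinger equations}, Comm. Pure Appl. Math. 62 (2009).
\bibitem{DOS} X. T. Duong, E. M. Ouhabaz and A. Sikora, \emph{Plancherel-type estimates and sharp spectral multipliers}, J. Funct. Anal. 196 (2002).
\bibitem{FS} D. Frey and R. Schippa, \emph{Strichartz estimates for equations with structured Lipschitz coefficients}, arXiv:2202.09260.
\bibitem{Fu} D. Fujiwara, \emph{Remarks on convergence of the Feynman path integrals}, Duke Math. J. 47 (1980).
\bibitem{GZZ} X. Gao, C. Zhang and J. Zhang, \emph{Sharp $L^p$ bounds for spectral clusters on compact manifolds with boundary}, arXiv:2612.43610.
\bibitem{Iv} O. Ivanovici, \emph{Dispersive estimates for the Schr\"odinger equation in a strictly convex domain and applications}, arXiv:2009.13810.
\bibitem{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998).
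\bibitem{KST} H. Koch, H. F. Smith and D. Tataru, \emph{Sharp $L^p$ bounds on spectral clusters for Lipschitz metrics}, arXiv:1207.2417.
\bibitem{MZ} C. K. Madsen and J. H. Zhao, \emph{Optical Filter Design and Analysis}, Wiley, 1999.
\bibitem{PV} F. Planchon and L. Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).
\bibitem{SS} H. F. Smith and C. D. Sogge, \emph{On Strichartz and eigenfunction estimates for low regularity metrics}, Math. Res. Lett. 1 (1994).
\bibitem{ST} H. F. Smith and D. Tataru, \emph{Sharp counterexamples for Strichartz estimates for low regularity metrics}, Math. Res. Lett. 9 (2002).
\bibitem{TVV} T. Tao, A. Vargas and L. Vega, \emph{A bilinear approach to the restriction and Kakeya conjectures}, J. Amer. Math. Soc. 11 (1998).
\end{thebibliography}

\end{document}
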